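\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmat}{Theorem~A$'$}
\newtheorem*{thmb}{Theorem~B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{problem}{Open problem}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\A{\mathbb A}
\newcommand\B{\mathbb B}
\newcommand\N{\mathcal N}
\newcommand\rel{\kappa\rightarrow(\kappa,(\kappa;{<}\kappa))^2}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\DeclareMathOperator{\reg}{Reg}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\dom}{dom}
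\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\pr}{Pr}

\title[Colorings and Souslin trees at the first Mahlo cardinal]{Complicated colorings and Souslin trees\\ at the first Mahlo cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Rinot and Zhang derived $\pr_1(\kappa,\kappa,\kappa,\chi)$ from $\square(\kappa)$ for all regular uncountable $\chi<\kappa$.
We show that, at an inaccessible $\kappa$, square and diamond together yield neither the case $\chi=\kappa$ nor a Souslin tree.
From a measurable cardinal, we obtain a model of $\gch$ in which the first Mahlo cardinal $\kappa$ satisfies $\square(\kappa)$ and $\diamondsuit(\kappa)$,
yet $\pr_1(\kappa,\kappa,2,\kappa)$ fails and there are no $\kappa$-Souslin trees.
\end{abstract}
\maketitle

\section{Introduction}

Let $\kappa$ be a regular uncountable cardinal.
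We study two objects, each an extreme witness to the failure of Ramsey's theorem at $\kappa$.

\begin{defn}[Shelah, \cite{Sh282}]\label{def_pr1}
A coloring $c:[\kappa]^2\rightarrow\theta$ witnesses $\pr_1(\kappa,\kappa,\theta,\chi)$ iff,
whenever $\sigma<\chi$ and $\mathcal A$ consists of $\kappa$ many pairwise disjoint members of $[\kappa]^\sigma$,
each $\tau<\theta$ is the only value of $c$ on $a\times b$ for some $a<b$ from $\mathcal A$.
\end{defn}

\begin{defn}
A \emph{$\kappa$-Souslin tree} is a tree of height $\kappa$ whose chains and antichains all have size less than $\kappa$.
\end{defn}

How little does it take to construct such objects? What is known depends on the kind of cardinal.

$\br$ For $\kappa=\aleph_1$, the principle $\diamondsuit$ provides both a witness to $\pr_1(\aleph_1,\aleph_1,2,\aleph_0)$ \cite{galvin} and a Souslin tree \cite{jensen}.
Martin's axiom for $\aleph_1$ dense sets rules out both \cite{galvin,ST}.

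$\br$ For $\kappa=\lambda^+$ with $\lambda$ uncountable, Todor\v{c}evi\'c's principle $\square(\kappa)$ is the key hypothesis.
Rinot and Zhang \cite{RZ} proved that it implies $\pr_1(\kappa,\kappa,\kappa,\lambda)$ when $\lambda$ is regular.
Rinot \cite{R17} proved that, under $\gch$, it gives a $\kappa$-Souslin tree.

$\br$ For $\kappa$ inaccessible, the strongest coloring principle is $\pr_1(\kappa,\kappa,\kappa,\kappa)$.
In $L$, this principle and the existence of a $\kappa$-Souslin tree are each equivalent to the failure of weak compactness \cite{RZst,jensen}.
Outside $L$, the constructions use guessing of a special kind.
Rinot and Zhang \cite{RZst} obtain the coloring from $\square(\kappa)+\diamondsuit^*(\kappa)$,
and also from $\diamondsuit(S)$ for a nonreflecting stationary $S\s\reg(\kappa)$.
Brodsky and Rinot \cite{BR} obtain the tree from $\diamondsuit(S)$ for any nonreflecting stationary $S\s\kappa$.

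Without guessing, one comes close.
By \cite{R14} and \cite[Theorem~A$'$]{RZ}, $\square(\kappa)$ alone implies $\pr_1(\kappa,\kappa,\kappa,\chi)$ for every regular uncountable $\chi<\kappa$.
For the related principle $\U(\ldots)$ of Lambie-Hanson and Rinot,
a nonreflecting stationary subset of $\reg(\kappa)$ already gives the fourth parameter $\kappa$ \cite{LR}.
The first Mahlo cardinal always has such a subset. This suggests the following.

\begin{question} Assume $\gch$, and let $\kappa$ be inaccessible.
\begin{enumerate}
\item Does $\square(\kappa)+\diamondsuit(\kappa)$ yield a $\kappa$-Souslin tree? Does it yield $\pr_1(\kappa,\kappa,\kappa,\kappa)$?
\item Does either conclusion follow if $\kappa$ is the first Mahlo cardinal?
\end{enumerate}
\end{question}

All the answers are negative, even when the hypotheses of (1) and (2) are combined.

\begin{thma} Relative to a measurable cardinal, it is consistent with $\gch$ that the first Mahlo cardinal $\kappa$
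satisfies $\square(\kappa)$ and $\diamondsuit(\kappa)$, and there are no $\kappa$-Souslin trees.
\end{thma}

The same model shows that the requirement $\chi<\kappa$ in \cite[Theorem~A$'$]{RZ} is necessary, even for two colors.

\begin{thmat} In the model of Theorem~A, $\pr_1(\kappa,\kappa,\kappa,\chi)$ holds for every $\chi<\kappa$, whereas $\pr_1(\kappa,\kappa,2,\kappa)$ fails.
\end{thmat}

Both theorems come from one positive partition relation.
Its version for $\omega_1$ and finite sets is the relation that Todor\v{c}evi\'c \cite{Tod83} forced in his work on the S-space problem.

\begin{defn}\label{def_rel}
We write $\rel$ iff every $c:[\kappa]^2\rightarrow2$ satisfies one of the following:
\begin{enumerate}
\item there is a $0$-homogeneous set of size $\kappa$;
\item there are $A\in[\kappa]^\kappa$, an ordinal $\sigma<\kappa$, and a family $\mathcal B$ of $\kappa$ many pairwise disjoint members of $[\kappa]^\sigma$,
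such that $1\in c[\{\alpha\}\times b]$ whenever $\alpha\in A$, $b\in\mathcal B$ and $\alpha<\min(b)$.
\end{enumerate}
\end{defn}

To obtain it, we force with a poset that makes $\kappa$ non-Mahlo and adds a coherent sequence together with a thread.
In the extension, the relevant trees have cofinal branches, and these guide the construction of homogeneous sets.
Our model is generated by the coherent sequence and the homogeneous sets alone.
The difficulty is to show that the discarded objects cannot be recovered from the retained ones.
For this, we show that a generic filter can \emph{shelter} a condition lying outside it,
keeping the retained objects consistent with that condition until the condition takes over their construction.
Handing the construction back and forth produces two different generic filters with the same retained objects.

Several ingredients are borrowed.
Studying a cardinal through a further extension that revives an elementary embedding is the method of Kunen \cite{kunen}.
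Hayut and Lambie-Hanson \cite{HL} used threads in this way to combine $\square(\kappa)$ with stationary reflection.
The preparation destroys Mahlo cardinals in the manner of Boos \cite{boos},
and our branches play the part of the promises used in forcing without adding reals (see \cite{AT}).
The new ingredient is the sheltering argument, which gives:

\begin{thmb} Suppose that $\gch$ holds and $\kappa$ is measurable. In some cofinality-preserving forcing extension:
\begin{enumerate}
\item $\gch$ holds, and $\kappa$ is the first Mahlo cardinal;
\item $\square(\kappa)$ holds, and so does $\diamondsuit(E^\kappa_\chi)$ for every $\chi\in\reg(\kappa)$;
\item $\rel$.
\end{enumerate}
\end{thmb}

\section{Preliminaries}

By \emph{inaccessible} we mean strongly inaccessible.
We write $\reg(\kappa)$ for the set of infinite regular cardinals below $\kappa$, and $E^\kappa_\chi$ for the set of ordinals below $\kappa$ of cofinality $\chi$.
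For a set of ordinals $A$, $\acc(A)$ is the set of nonzero $\alpha\in A$ with $\sup(A\cap\alpha)=\alpha$,
and $[A]^\sigma$ is the family of its subsets of order type $\sigma$. Pairs are written in increasing order.
For sets of ordinals, $a<b$ means that all of $a$ lies below all of $b$.
In forcing, $q\le p$ means that $q$ is stronger than $p$.

\begin{defn}[Todor\v{c}evi\'c, \cite{Tod87}]
A sequence $\langle C_\beta\mid\beta<\delta\rangle$ is \emph{coherent} iff each $C_\beta$ is a closed subset of $\beta$ with $\sup(C_\beta)=\sup(\beta)$,
and $C_\alpha=C_\beta\cap\alpha$ whenever $\alpha\in\acc(C_\beta)$.
A \emph{thread} is a club $D\s\delta$ with $D\cap\alpha=C_\alpha$ for all $\alpha\in\acc(D)$.
The principle $\square(\kappa)$ says that some coherent sequence of length $\kappa$ has no thread.
\end{defn}

A coherent sequence of length $\kappa$ has at most one thread, since any two clubs in $\kappa$ have cofinally many common accumulation points.

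\begin{defn} For $c:[\kappa]^2\rightarrow2$, let
$$T(c):=\{c(\cdot,\beta)\restriction\varepsilon\mid\varepsilon\le\beta<\kappa\}.$$
A \emph{$c$-branch} is a function $f:\kappa\rightarrow2$ such that $f\restriction\varepsilon\in T(c)$ for all $\varepsilon<\kappa$.
\end{defn}

We need two standard facts.

\begin{fact}[Kurepa; see {\cite[\S7]{kanamori}}]\label{kurepa}
If $\lambda<\kappa$, then a tree of height $\kappa$ whose levels have size less than $\lambda$ has a cofinal branch.
\end{fact}

\begin{fact}\label{cohen} Suppose that $\kappa$ is inaccessible, $S\s\kappa$ is stationary, and $A\s\kappa$ is generic for $({}^{<\kappa}2,\supseteq)$.
Then $\langle\{\beta<\alpha\mid\alpha+\beta\in A\}\mid\alpha\in S\rangle$ witnesses $\diamondsuit(S)$ in the extension.
\end{fact}

\begin{defn} For an inaccessible $\alpha$, the poset $\A(\alpha)$ consists of all functions $p$ on $\alpha^+$ such that:
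\begin{itemize}
\item $p(0)$ is a closed bounded subset of $\alpha$ with no inaccessible elements;
\item $p(\nu)\in{}^{<\alpha}\alpha$ for $0<\nu<\alpha^+$;
\item $\supp(p):=\{\nu\mid p(\nu)\neq\emptyset\}$ has size less than $\alpha$.
\end{itemize}
The order is end-extension in each coordinate.
The \emph{limit} of a descending sequence is formed by taking unions coordinatewise, and then taking the closure in coordinate $0$.
\end{defn}

\begin{fact}\label{closure}
The limit of a descending sequence $\langle p_i\mid i<\delta\rangle$ in $\A(\alpha)$, with $\delta<\alpha$, is a condition,
provided that $\delta=\omega$ or that $p_0(0)$ has an element above $|\delta|$.
Consequently, $\A(\alpha)$ is $\lambda$-strategically closed for every $\lambda<\alpha$, and adds no new sequences of ordinals of length less than $\alpha$.
It also has the $\alpha^+$-cc.
\end{fact}

Indeed, the proviso guarantees that a new supremum in coordinate $0$ is not inaccessible. The chain condition follows from the $\Delta$-system lemma.

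\begin{lemma}\label{ground} Suppose that $\gch$ holds and $\kappa$ is measurable.
There is a cofinality-preserving forcing extension $V$, satisfying $\gch$ and having no Mahlo cardinals below $\kappa$, with the following property.
If $G$ is $\A(\kappa)$-generic over $V$, then in $V[G]$ there is an elementary embedding, with critical point $\kappa$,
from $V$ into an inner model closed under $\kappa$-sequences.
\end{lemma}
\begin{proof} This is a standard lifting argument; see \cite{cummings} for the general facts used.
Call the ground model $\bar V$. Let $\mathbb P$ be the Easton-support iteration of length $\kappa$ that forces with $\A(\alpha)$ at each Mahlo cardinal $\alpha$ of $\bar V$, and is trivial elsewhere.
Let $H$ be $\mathbb P$-generic, and put $V:=\bar V[H]$.
By Fact~\ref{closure} and the usual factor analysis, cofinalities and $\gch$ are preserved.
Stage $\alpha$ adds a club in $\alpha$ with no inaccessible elements, so no Mahlo cardinal remains below $\kappa$.

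Let $\bar\jmath:\bar V\rightarrow\bar M$ be the ultrapower by a normal measure on $\kappa$.
Then $\bar\jmath(\mathbb P)$ factors as $\mathbb P*\dot\A(\kappa)*\dot{\mathbb T}$.
Since $\mathbb P*\dot\A(\kappa)$ has the $\kappa^+$-cc, $\bar M[H][G]$ is closed under $\kappa$-sequences in $V[G]$.
In $\bar M[H][G]$, the poset $\mathbb T$ is $\kappa^+$-strategically closed and has $\bar\jmath(\kappa)$ many maximal antichains.
In $V[G]$, we have $|\bar\jmath(\kappa)|=\kappa^+$.
Meeting these antichains one at a time, we build in $V[G]$ a filter $H'$ that is $\mathbb T$-generic over $\bar M[H][G]$.
Conditions in $\mathbb P$ have bounded supports, so $\bar\jmath$ lifts to an embedding of $V$ into $\bar M[H][G][H']$.
The latter model contains every $\kappa$-sequence of ordinals from $V[G]$.
\end{proof}

\section{Theorem~B}

Throughout this section, $V$ is the model of Lemma~\ref{ground}, and $\A:=\A(\kappa)$.
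For $\xi<\kappa^+$, let $\A_\xi:=\{p\in\A\mid\supp(p)\s\xi\}$, and let $p\restriction\xi$ be the member of $\A_\xi$ that agrees with $p$ below $\xi$.
The poset $\A_\xi$ is a factor of $\A$, so an absolute statement about $\A_\xi$-names that is forced by $p$ is forced by $p\restriction\xi$.

The letter $G$ denotes an arbitrary $\A$-generic filter, and $G_\nu:=\bigcup\{p(\nu)\mid p\in G\}$.
Names for subsets of $\kappa$, and for functions from $\kappa$ or $[\kappa]^2$ to $2$, are taken to be nice names.
Thus each has size at most $\kappa$, and there are $\kappa^+$ of them. Fix the following:
\begin{itemize}
\item a name for an elementary embedding $j:(H_{\kappa^{+3}})^V\rightarrow M$ with critical point $\kappa$,
where $M$ is transitive and closed under $\kappa$-sequences in $V[G]$;
\item a function $d$ such that, for every $u\in\A$, every name $\dot f$ for a function from $\kappa$ to $2$, and every $\alpha<\kappa$,
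the condition $d(u,\dot f,\alpha)\le u$ decides $\dot f\restriction\alpha$,
and lies in $\A_\xi$ whenever $u\in\A_\xi$ and $\dot f$ is an $\A_\xi$-name;
\item a list $\langle\dot c^\zeta\mid\zeta<\kappa^+\rangle$ of the names for functions from $[\kappa]^2$ to $2$, in which each occurs cofinally often.
\end{itemize}

\subsection{The coherent sequence}
Let $\mathbb S$ be the set of coherent sequences $s=\langle C^s_\beta\mid\beta\le\gamma^s\rangle$ such that $\gamma^s<\kappa$ is zero or a limit ordinal.
Put $s'\le s$ iff $s\s s'$ and $C^{s'}_{\gamma^{s'}}\cap\gamma^s=C^s_{\gamma^s}$.
A descending sequence of length less than $\kappa$ has a natural limit.
If the sequence is eventually constant, this is its eventual value.
Otherwise, take the union of its terms, and put the union of their top clubs on top.

In coordinate $1$, we identify $\kappa$ with $\mathbb S$ by a fixed bijection.
For $x\in{}^{<\kappa}\mathbb S$, define $s(x)\in\mathbb S$ by recursion.
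Start with $s(\emptyset):=\langle\emptyset\rangle$.
Let $s(x{}^\smallfrown\langle s'\rangle)$ be $s'$ if $s'\le s(x)$, and $s(x)$ otherwise. At limit lengths, take natural limits.

By genericity, $\vec C=\langle C_\beta\mid\beta<\kappa\rangle:=\bigcup_{i<\kappa}s(G_1\restriction i)$ is a coherent sequence of length $\kappa$.
The union $D$ of the top clubs of the sequences $s(G_1\restriction i)$ is its thread.

\subsection{Homogeneous sets and shelters}
In the next subsection, we shall choose an unbounded set $\Sigma\s\kappa^+\setminus2$, and attach the following data to each $\nu\in\Sigma$:
\begin{itemize}
\item an $\A_\nu$-name $\dot c_\nu$ for a coloring $c_\nu:[\kappa]^2\rightarrow2$;
\item a set $\N_\nu$ of $\kappa$ many $\A_\nu$-names for functions from $\kappa$ to $2$;
\item a bijection between $\kappa$ and the set of \emph{instructions}, that is, pairs $(L,e)$ with $L\s\N_\nu$, $|L|<\kappa$ and $e<2$;
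\item for each $q\in\A$, a map $\Lambda^q_\nu:\N_\nu\rightarrow\N_\nu$ that depends only on $q\restriction\nu$.
\end{itemize}
We first explain how the data are used. Through the bijection, we read $p(\nu)$ and $G_\nu$ as sequences of instructions.

\begin{defn}\label{run} Let $\nu\in\Sigma$, and let $x=\langle(L_i,e_i)\mid i<\gamma\rangle$ be a sequence of instructions, with $\gamma\le\kappa$.
In $V[G]$, define $A=A_\nu(x)\s\gamma$ by recursion on $i<\gamma$.
A name $\dot f$ is \emph{accepted at time $i$} iff $\dot f\in L_i$ and $\dot f^G$ is a $c_\nu$-branch that vanishes on $A\cap i$.
Put $i$ into $A$ iff:
\begin{itemize}
\item $e_i=1$;
\item $c_\nu(\alpha,i)=0$ for all $\alpha\in A\cap i$; and
\item $\dot f^G(i)=0$ for every $\dot f$ accepted at some time $\le i$.
\end{itemize}
Finally, let $A_\nu:=A_\nu(G_\nu)$.
\end{defn}

The set $A_\nu(x)$ is $0$-homogeneous for $c_\nu$, and the value of every accepted name vanishes on all of it.
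For $\gamma<\kappa$, the recursion takes place in $V[G\cap\A_\nu]$.

\begin{defn} A condition $p$ is \emph{settled} iff, for every $\nu\in\Sigma$,
$p\restriction\nu$ decides both $A_\nu(p(\nu))$ and the set of names accepted along $p(\nu)$.
The decided values are denoted by $a^p_\nu$ and $F^p_\nu$.
\end{defn}

The settled conditions are dense in each $\A_\xi$.
To see this, use distributivity to build a descending sequence $\langle p_n\mid n<\omega\rangle$ in $\A_\xi$
such that $p_{n+1}$ decides the two objects for $p_n(\nu)$, for all $\nu\in\Sigma\cap\supp(p_n)$. Its limit is settled.

\begin{defn}\label{shelter} Let $q$ be a settled condition, not necessarily in $G$. We say that $G$ \emph{shelters} $q$ iff:
\begin{enumerate}
\item[(i)] $s(q(1))\s\vec C$;
\item[(ii)] for every $\nu\in\Sigma$, $A_\nu\cap\dom(q(\nu))=a^q_\nu$, and $\Lambda^q_\nu(\dot f)^G$ vanishes on $A_\nu$ for all $\dot f\in F^q_\nu$.
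\end{enumerate}
Write $p\rhd q$ iff $q$ is settled and $p$ forces that $G$ shelters $q$.
\end{defn}

Clause~(ii) at $\nu$ depends on $q$ only through $q\restriction(\nu+1)$, and is vacuous for $\nu\notin\supp(q)$.
So, for $q\in\A_\xi$, the last two definitions involve only the data attached to $\Sigma\cap\xi$.
Note also that $p'\le p\rhd q$ implies $p'\rhd q$.
Inside $M$, all these notions refer to the $j$-images of the data.

\subsection{The recursion}
Along with the data, we define names for conditions $r_\xi(q)\in j(\A)$, for all $q\in\A$ and $2\le\xi<\kappa^+$.
The condition $r_\xi(q)$ is an attempt to extend $j(q)$ so that it reproduces $\vec C$ and the sets $A_\nu$, $\nu\in\Sigma\cap\xi$.
The following will be immediate from the construction:
\begin{enumerate}
\item[(R1)] $\langle r_\xi(q)\mid2\le\xi<\kappa^+\rangle$ is a descending sequence below $j(q)$;
\item[(R2)] $r_\xi(q)$ agrees with $j(q)$ from coordinate $j(\xi)$ on, and $r_\xi(q)\restriction j(\xi)=r_\xi(q\restriction\xi)$.
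\end{enumerate}

To define $r_2(q)$, let $\gamma:=\gamma^{s(q(1))}$. Let $s^*\in j(\mathbb S)$ be the extension of $\vec C$ given by
$$C_\kappa:=D,\quad C_{\kappa+n+1}:=\{\kappa+n\},\quad C_{\kappa+\omega}:=C_\gamma\cup\{\gamma\}\cup\{\kappa+n+1\mid n<\omega\}.$$
Obtain $r_2(q)$ from $j(q)$ by adding the point $\kappa+1$ to coordinate $0$, and appending $s^*$ to coordinate $1$.
If $s(q(1))\s\vec C$, then $s^*\le s(q(1))$, and hence
\begin{equation}\label{jump}
r_2(q)\text{ forces that the new coherent sequence extends }\vec C\text{ and that }\kappa\notin j(\dot D).
\end{equation}

Every descending sequence of length less than $\kappa^+$ whose terms have $\kappa+1$ in coordinate $0$ has a limit in $j(\A)$.
This follows from Fact~\ref{closure} and the closure of $M$.
So, at a limit ordinal $\xi$, we let $r_\xi(q)$ be the limit of the earlier conditions. For $\xi\notin\Sigma$, we let $r_{\xi+1}(q):=r_\xi(q)$.

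We now describe stage $\zeta<\kappa^+$, at which the $\zeta^{\text{th}}$ element of $\Sigma$ is chosen.
Let $\xi\ge2$ be least above all the elements chosen so far.

\smallskip
$\br$ \emph{The coordinate and the names.}
For a large regular $\Theta$, take $N\prec H_\Theta$ of size $\kappa$, closed under sequences of length less than $\kappa$.
We require that $N$ contain $\A$, $\xi$, $d$, $\dot c^\zeta$, the name for $j$, and a function sending each $q$ to a name for $r_\xi(q)$.
The next element of $\Sigma$ is $\nu:=N\cap\kappa^+$. Thus $N\cap\A=\A_\nu$, and $r_\nu(q)=r_\xi(q)$ for all $q$.

Let $\N_\nu$ be the set of all names in $N$ for functions from $\kappa$ to $2$.
These names, as well as $\dot c^\zeta$, are subsets of $N$, so they are $\A_\nu$-names.
Fix an injective enumeration $\langle\dot f_i\mid i<\kappa\rangle$ of $\N_\nu$, and a bijection between $\kappa$ and the instructions.

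\smallskip
$\br$ \emph{The coloring.}
The \emph{basic statements} about a name $\dot c$ are those of the form ``$\dot c(\alpha,\beta)=0$'' or ``$t\notin T(\dot c)$'', where $\alpha<\beta<\kappa$ and $t\in{}^{<\kappa}2$.
We demand:
\begin{enumerate}
\item[$(\star)_\nu$] if $p,q\in\A_\nu$ and $p\rhd q$, then every basic statement about $\dot c_\nu$ that is forced by $q$ is forced by $p$.
\end{enumerate}
This refers only to earlier data. Let $\dot c_\nu:=\dot c^\zeta$ if this choice meets the demand.
Otherwise, let $\dot c_\nu$ be the canonical name for the constant coloring $0$.

\smallskip
$\br$ \emph{The maps $\Lambda^q_\nu$.}
Given $q\in\A$, define in $V[G]$ a descending sequence $\langle u_i\mid i\le\kappa\rangle$ in $j(\A_\nu)$ by
$$u_0:=r_\nu(q\restriction\nu),\qquad u_{i+1}:=j(d)(u_i,j(\dot f_i),\kappa),$$
taking limits at limit steps. Let $g_i:\kappa\rightarrow2$ be the value of $j(\dot f_i)\restriction\kappa$ decided by $u_{i+1}$.
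For each $i<\kappa$, the function $g_i$ is defined from $j$, $d$, $r_\xi(q\restriction\nu)$ and $\langle\dot f_{i'}\mid i'\le i\rangle$,
all of which have names in $N$.
By elementarity, some member of $\N_\nu$ is forced by every condition to equal $g_i$. Let $\Lambda^q_\nu(\dot f_i)$ be such a name.

\smallskip
$\br$ \emph{The condition $r_{\nu+1}(q)$.}
In $V[G]$, let
$$L^q_\nu:=\{j(\dot f)\mid\dot f\in\N_\nu\text{ and }\Lambda^q_\nu(\dot f)^G\text{ vanishes on }A_\nu\}.$$
This set lies in $M$ and has size less than $j(\kappa)$ there.
Let $r_{\nu+1}(q)$ agree with $u_\kappa$ below $j(\nu)$, and with $j(q)$ above $j(\nu)$.
In coordinate $j(\nu)$, extend $j(q(\nu))$ to length $\kappa$ by placing at each new position $i$ the instruction $(L^q_\nu,e_i)$, where $e_i=1$ iff $i\in A_\nu$.
By the choice of $u_\kappa$,
\begin{equation}\label{vanish}
r_{\nu+1}(q)\text{ forces that every member of }L^q_\nu\text{ vanishes on }A_\nu.
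\end{equation}
This completes the recursion.

\subsection{Handing over}
For a settled $p$ and any $q\in\A$, let $p\oplus q$ be the extension of $p$ obtained by appending, in each coordinate $\nu\in\Sigma\cap\supp(p)$, the instruction
$$(\{\Lambda^q_\nu(\Lambda^p_\nu(\dot f))\mid\dot f\in F^p_\nu\},0).$$
Note that $(p\oplus q)\restriction\xi=(p\restriction\xi)\oplus(q\restriction\xi)$. As the settled conditions are dense, genericity gives:
\begin{equation}\label{dense}
\text{if }p_0\in G\cap\A_\xi,\text{ then }p\oplus q\in G\text{ for some settled }p\le p_0\text{ in }\A_\xi.
\end{equation}

The next lemma is the heart of the proof. It says that a condition sheltered by $G$ can be extended to shelter members of $G$.

\begin{lemma}\label{main} Let $2\le\xi<\kappa^+$. For every generic $G$:
\begin{enumerate}
\item if $p,q\in\A_\xi$ are settled, $G$ shelters $q$, and $p\oplus q\in G$, then $r_\xi(q)\rhd j(p)$ holds in $M$;
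\item if $\xi\in\Sigma$, $p$ is settled, and $G$ shelters $p\restriction\xi$,
then $\Lambda^p_\xi(\dot f)^G$ is a $c_\xi$-branch vanishing on $a^p_\xi$, for every $\dot f\in F^p_\xi$.
\end{enumerate}
\end{lemma}
\begin{proof} We argue by induction on $\xi$, for all conditions and all generic filters at once.

For $\xi=2$, Clause~(1) follows from \eqref{jump}, because $s(p(1))\s\vec C$.
If $\xi$ is a limit ordinal, then the induction hypothesis, (R1) and (R2) give $r_\xi(q)\rhd j(p\restriction\xi')$ whenever $2\le\xi'<\xi$.
Since $\supp(j(p))=j[\supp(p)]$, it follows that $r_\xi(q)\rhd j(p)$.
Passing from $\xi\notin\Sigma$ to $\xi+1$ adds no requirement.

So, suppose that $\nu\in\Sigma$ and that (1) holds for $\nu$. We shall prove (2) for $\nu$, and (1) for $\nu+1$.

\begin{claim}\label{agree} Suppose that $q\in\A_\nu$ is settled and that $G$ shelters $q$.
\begin{enumerate}
\item[(a)] If a basic statement about $\dot c_\nu$ is true in $V[G]$, then $r_\nu(q)$ forces the same statement about $j(\dot c_\nu)$.
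\item[(b)] Let $\dot g\in\N_\nu$, and let $a$ be a bounded subset of $\kappa$.
If $r_\nu(q)$ forces that $j(\dot g)$ is a $j(\dot c_\nu)$-branch vanishing on $a$, then $\Lambda^q_\nu(\dot g)^G$ is a $c_\nu$-branch vanishing on $a$.
\end{enumerate}
\end{claim}
\begin{proof} (a) By \eqref{dense}, the statement is forced by a settled $p\in\A_\nu$ with $p\oplus q\in G$.
By (1) for $\nu$, we have $r_\nu(q)\rhd j(p)$. Now apply the $j$-image of $(\star)_\nu$.

(b) Put $h:=\Lambda^q_\nu(\dot g)^G$. Some extension of $r_\nu(q)$ forces that $j(\dot g)\restriction\kappa=h$.
Hence $h$ vanishes on $a$, and this extension forces $h\restriction\varepsilon\in T(j(\dot c_\nu))$ for each $\varepsilon<\kappa$.
As $h\restriction\varepsilon\in V$, Clause~(a) shows that $h\restriction\varepsilon\in T(c_\nu)$.
\end{proof}

For (2), let $\dot f\in F^p_\nu$. Then $p\restriction\nu$ forces that $\dot f$ is a $\dot c_\nu$-branch vanishing on $a^p_\nu$.
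Since $r_\nu(p\restriction\nu)\le j(p\restriction\nu)$, the conclusion follows from Claim~\ref{agree}(b), applied to $p\restriction\nu$.

For (1), let $p,q\in\A_{\nu+1}$ be as in the hypothesis.
Put $\bar p:=p\restriction\nu$, $\bar q:=q\restriction\nu$ and $r:=r_{\nu+1}(q)$.
Then $r\le r_\nu(\bar q)\rhd j(\bar p)$.
It remains to show that $r$ forces Definition~\ref{shelter}(ii) for $j(p)$ at the coordinate $j(\nu)$.

\begin{claim}\label{relay} Let $\dot f\in F^p_\nu$ and $\dot g:=\Lambda^p_\nu(\dot f)$.
Then $r$ forces that $j(\dot g)$ is a $j(\dot c_\nu)$-branch, and $j(\dot g)\in L^q_\nu$.
\end{claim}
\begin{proof} By (2), every $p'\rhd\bar p$ forces that $\dot g$ is a $\dot c_\nu$-branch vanishing on $a^p_\nu$.
By elementarity, $r_\nu(\bar q)$ forces that $j(\dot g)$ is a $j(\dot c_\nu)$-branch vanishing on $a^p_\nu$.
Claim~\ref{agree}(b) now shows that $\Lambda^q_\nu(\dot g)^G$ is a $c_\nu$-branch vanishing on $a^p_\nu$.

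As $p\oplus q\in G$, we have $a^p_\nu=A_\nu\cap\dom(p(\nu))$, and the name $\Lambda^q_\nu(\dot g)$ is listed by $G_\nu$ at time $\dom(p(\nu))$.
So this name is accepted, and its value vanishes on $A_\nu$.
\end{proof}

Force with $j(\A)$ over $M$ below $r$, and let $A'$ be the set that Definition~\ref{run} produces in coordinate $j(\nu)$. Put $\gamma:=\dom(q(\nu))$.
Since $r\le j(q)$ and $G$ shelters $q$, we have
$$A'\cap\gamma=a^q_\nu=A_\nu\cap\gamma,$$
and the names accepted before time $\gamma$ form the set $j[F^q_\nu]\s L^q_\nu$.
Thus all names accepted before time $\kappa$ lie in $L^q_\nu$, and by \eqref{vanish} their values vanish on $A_\nu$.
By Claim~\ref{agree}(a), $A_\nu$ is $0$-homogeneous for the coloring named by $j(\dot c_\nu)$.
It follows by induction on $i\in[\gamma,\kappa)$ that $i\in A'$ iff $e_i=1$. That is, $A'\cap\kappa=A_\nu$.

In particular, $A'\cap\dom(p(\nu))=a^p_\nu$.
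Moreover, by Claim~\ref{relay} and \eqref{vanish}, for each $\dot f\in F^p_\nu$, the name $j(\Lambda^p_\nu(\dot f))$ is accepted at time $\gamma$,
so its value vanishes on $A'$. As $j(F^p_\nu)=j[F^p_\nu]$, this is the required clause.
\end{proof}

\begin{cor}\label{exchange} If $p\rhd q$, then there are $p'\le p$ and $q'\le q$ such that $q'\rhd p'$.
\end{cor}
\begin{proof} Fix $\xi\ge2$ with $p,q\in\A_\xi$, and a generic $G$ containing $p$.
By \eqref{dense}, there is a settled $p'\le p$ in $\A_\xi$ with $p'\oplus q\in G$.
Then $r_\xi(q)\le j(q)$ and $r_\xi(q)\rhd j(p')$. The elementarity of $j$ provides $q'$.
\end{proof}

Let $\B$ be the complete subalgebra of the Boolean completion of $\A$ generated by the values of the statements
``$\alpha\in\dot C_\beta$'' and ``$\alpha\in\dot A_\nu$'', for $\alpha,\beta<\kappa$ and $\nu\in\Sigma$.

\begin{lemma}\label{invariance} If $p\rhd q$, $b\in\B$ and $q\le b$, then $p\le b$.
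\end{lemma}
\begin{proof} Suppose not. By extending $p$, we may assume that $p\le\neg b$.
Pass to a collapse extension in which the dense open subsets of $\A$ from $V$ can be listed as $\langle O_n\mid n<\omega\rangle$.
We build descending sequences $\langle p_n\mid n<\omega\rangle$ and $\langle q_n\mid n<\omega\rangle$ with $p_n\rhd q_n$, starting from $p$ and $q$.
Given $p_n\rhd q_n$, extend $p_n$ into $O_n$, and use Corollary~\ref{exchange} to get extensions $q'\rhd p'$.
Then extend $q'$ into $O_n$, and use the corollary again to get $p_{n+1}\rhd q_{n+1}$.

The two sequences generate $V$-generic filters $G\ni p$ and $G'\ni q$, and $G$ shelters every $q_n$.
Hence the coherent sequence of $G$ extends every $s(q_n(1))$, so it equals that of $G'$.
Likewise, for $\nu\in\Sigma$, the two versions of $A_\nu$ agree below each $\dom(q_n(\nu))$, and these ordinals are cofinal in $\kappa$.
So $G$ and $G'$ agree on the generators of $\B$.
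Generic filters respect complements and joins from $V$, so they agree on all of $\B$.
But $G$ contains $\neg b$ and $G'$ contains $b$. This is a contradiction.
\end{proof}

\begin{cor}\label{transfer} Suppose that $2\le\xi<\kappa^+$, $q\in\A_\xi$ is settled, and $G$ shelters $q$.
If $b\in\B$ lies above a member of $G\cap\A_\xi$, then $r_\xi(q)\le j(b)$.
\end{cor}
\begin{proof} By \eqref{dense} and Lemma~\ref{main}(1), there is $p\le b$ with $r_\xi(q)\rhd j(p)$. Apply the $j$-image of Lemma~\ref{invariance}.
\end{proof}

\subsection{The model}
Together with Lemma~\ref{ground}, the next theorem establishes Theorem~B.

\begin{thm} The model $W:=V[G\cap\B]$ has the same cofinalities as $V$, and satisfies Clauses (1)--(3) of Theorem~B.
\end{thm}
\begin{proof} We have $V\s W\s V[G]$.
By Fact~\ref{closure} and since $|\A|=\kappa^+$, the three models have the same cofinalities and the same $V_\kappa$, and they all satisfy $\gch$.
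So, in $W$, $\kappa$ is inaccessible and no smaller cardinal is Mahlo.
The sequence $\vec C$ and the sets $A_\nu$ belong to $W$.

\begin{claim} In $W$, $\kappa$ is Mahlo and $\vec C$ witnesses $\square(\kappa)$.
\end{claim}
\begin{proof} Let $\dot X$ be a name equivalent to a $\B$-name for a club in $\kappa$, and let $q$ be settled.
We shall find an extension of $q$ forcing that $\dot X\setminus\dot D$ contains an inaccessible cardinal.
This shows that $\kappa$ is Mahlo in $W$ and that $D$, the only thread of $\vec C$ in $V[G]$, is not in $W$.

Let $q^+$ be the result of appending to $q$, in each coordinate $\nu\in\Sigma\cap\supp(q)$, the instruction $(\Lambda^q_\nu[F^q_\nu],0)$.
Consider a generic $G$ containing $q^+$.
If $G$ shelters $q\restriction\nu$, then by Lemma~\ref{main}(2) all names appended in coordinate $\nu$ are accepted.
So, by induction on $\nu$, $G$ shelters $q$.

Choose $\xi\ge2$ such that $q\in\A_\xi$ and $\dot X$ is an $\A_\xi$-name.
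By Corollary~\ref{transfer}, $r_\xi(q)$ forces $\alpha\in j(\dot X)$ for every $\alpha\in\dot X^G$. It therefore forces $\kappa\in j(\dot X)$.
By \eqref{jump}, it also forces $\kappa\notin j(\dot D)$.
Since $\kappa$ is inaccessible in $M$ and $r_\xi(q)\le j(q)$, elementarity gives the desired extension of $q$.
\end{proof}

\begin{claim} In $W$, $\diamondsuit(E^\kappa_\chi)$ holds for every $\chi\in\reg(\kappa)$.
\end{claim}
\begin{proof} Take $\nu\in\Sigma$ such that $\dot c_\nu$ names the constant coloring $0$.
Its only branch is the zero function, so $A_\nu$ is the set of positions at which the instruction in $G_\nu$ has second entry $1$.
Thus $V[G]$ is obtained from an intermediate model by adding the Cohen set $A_\nu$.
Fact~\ref{cohen} gives a sequence in $W$ that witnesses $\diamondsuit(E^\kappa_\chi)$ in $V[G]$, and hence in $W$.
\end{proof}

It remains to verify the partition relation.
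Let $c:[\kappa]^2\rightarrow2$ be in $W$, and choose a name $\dot c$ for it that is equivalent to a $\B$-name for a coloring.
The basic statements about $\dot c$ have their values in $\B$.
So, by Lemma~\ref{invariance}, $\dot c_\nu=\dot c$ at each of the $\kappa^+$ many stages $\zeta$ with $\dot c^\zeta=\dot c$.

\begin{claim} Every condition forces that there is a $\dot c$-branch.
\end{claim}
\begin{proof} The trivial condition $q$ is sheltered by every generic $G$.
Choose $\xi\ge2$ such that $\dot c$ is an $\A_\xi$-name, and extend $r_\xi(q)$ to decide $j(\dot c)(\cdot,\kappa)$, say as $f:\kappa\rightarrow2$.
This extension forces $f\restriction\varepsilon\in T(j(\dot c))$ for all $\varepsilon<\kappa$.
By Corollary~\ref{transfer}, $f\restriction\varepsilon\in T(\dot c^G)$ for all $\varepsilon<\kappa$.
\end{proof}

At each of the stages just mentioned, $\dot c\in N$, so $\N_\nu$ contains a name that is forced to be a $\dot c$-branch.
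By genericity, we may fix one such $\nu$ for which the first instruction of $G_\nu$ lists such a name.

Suppose that Definition~\ref{def_rel}(2) fails for $c$ in $W$.
We shall show that the $0$-homogeneous set $A_\nu$ is unbounded in $\kappa$.
As $G_\nu$ is generic over $V[G\cap\A_\nu]$, the following suffices.

\begin{claim} Let $x$ be a sequence of instructions of length $\gamma$, with $0<\gamma<\kappa$ and $x(0)=G_\nu(0)$.
Then $x$ has an extension $y$ of length less than $\kappa$ such that $A_\nu(y)\nsubseteq\gamma$.
\end{claim}
\begin{proof} Put $a:=A_\nu(x)$, and let $F$ be the set of values of the names accepted along $x$.
Then $0<|F|<\kappa$, and the members of $F$ are $c$-branches vanishing on $a$. The set
$$X:=\{\alpha\in\kappa\setminus\gamma\mid c(\alpha',\alpha)=0\text{ for all }\alpha'\in a\}$$
belongs to $W$.
For $f\in F$ and $\varepsilon\in[\gamma,\kappa)$, choose $\beta_{f,\varepsilon}\ge\varepsilon$ with $c(\cdot,\beta_{f,\varepsilon})\restriction\varepsilon=f\restriction\varepsilon$.
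Each $\beta_{f,\varepsilon}$ lies in $X$, so $X$ is unbounded.

If all members of $F$ vanish at some $\alpha\in X$, then extend $x$ by the instruction $(\emptyset,0)$ up to position $\alpha$, and place $(\emptyset,1)$ at $\alpha$.
The resulting $y$ has $\alpha\in A_\nu(y)$, as desired.

Suppose that there is no such $\alpha$, and put $\chi:=|F|$.
For each $\varepsilon\in[\gamma,\kappa)$, the set $b:=\{\beta_{f,\varepsilon}\mid f\in F\}$ then satisfies
$$b\s\kappa\setminus\varepsilon,\quad|b|\le\chi,\quad\text{and}\quad1\in c[\{\alpha\}\times b]\text{ for all }\alpha\in X\cap\varepsilon.$$
Such a set lies in $V_\kappa$, so $W$ knows that there is one for every $\varepsilon\in[\gamma,\kappa)$.
Working in $W$, by recursion on $i<\kappa$, pick $\alpha_i\in X$ above all earlier sets $b_{i'}$, and then pick $b_i$ as displayed for $\varepsilon:=\alpha_i+1$.
As $\chi^+<\kappa$, some $\kappa$ many of the sets $b_i$ have the same order type.
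Together with $\{\alpha_i\mid i<\kappa\}$, they witness Definition~\ref{def_rel}(2) in $W$. This is a contradiction.
\end{proof}

Thus $A_\nu$ witnesses Definition~\ref{def_rel}(1) in $W$.
\end{proof}

\section{Connecting the partition relation with trees and $\pr_1$}

\begin{prop}\label{trees} Suppose that $\kappa$ is inaccessible and $\rel$. Then there are no $\kappa$-Souslin trees.
\end{prop}
\begin{proof} Let $(T,<_T)$ be a tree of height $\kappa$, and pick a node $t_\alpha$ on each level $\alpha<\kappa$.
Define $c:[\kappa]^2\rightarrow2$ by letting $c(\alpha,\beta)=1$ iff $t_\alpha<_Tt_\beta$.
A $0$-homogeneous set of size $\kappa$ gives an antichain of size $\kappa$.

So, suppose that $A$, $\sigma$ and $\mathcal B$ are as in Definition~\ref{def_rel}(2).
For every $\varepsilon<\kappa$, some $b\in\mathcal B$ lies above $\varepsilon$.
Each $t_\alpha$ with $\alpha\in A\cap\varepsilon$ is below some $t_\beta$ with $\beta\in b$, so $\{t_\alpha\mid\alpha\in A\cap\varepsilon\}$ is covered by $|\sigma|$ chains.
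Since $|\sigma|^+<\kappa$, it follows that $\{t_\alpha\mid\alpha\in A\}$ contains no antichain of size $|\sigma|^+$.
Its downward closure is therefore a tree of height $\kappa$ with levels of size at most $|\sigma|$.
By Fact~\ref{kurepa}, $T$ has a chain of size $\kappa$.
\end{proof}

\begin{prop}\label{colorings} If $\rel$, then $\pr_1(\kappa,\kappa,2,\kappa)$ fails.
\end{prop}
\begin{proof} Let $c:[\kappa]^2\rightarrow2$.
If there is a $0$-homogeneous set of size $\kappa$, then its singletons form a family on which the color $1$ is not attained.
Otherwise, take $A$, $\sigma$ and $\mathcal B$ as in Definition~\ref{def_rel}(2).
Recursively choose $\alpha_i\in A$ and $b_i\in\mathcal B$, for $i<\kappa$,
such that $\alpha_i<\min(b_i)$ and the sets $a_i:=\{\alpha_i\}\cup b_i$ are $<$-increasing.
These sets have order type $1+\sigma$, and $1\in c[a_i\times a_{i'}]$ whenever $i<i'$.
So no pair of them has the constant color $0$.
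\end{proof}

Theorems A and A$'$ now follow.

\begin{cor} If a measurable cardinal is consistent, then it is consistent with $\gch$ that the first Mahlo cardinal $\kappa$ satisfies the following:
\begin{enumerate}
\item $\square(\kappa)$ and $\diamondsuit(\kappa)$ hold, and there are no $\kappa$-Souslin trees;
\item $\pr_1(\kappa,\kappa,\kappa,\chi)$ holds for every $\chi<\kappa$, and $\pr_1(\kappa,\kappa,2,\kappa)$ fails.
\end{enumerate}
\end{cor}
\begin{proof} Start from $L[U]$, where $\gch$ holds, and apply Theorem~B and Propositions \ref{trees} and~\ref{colorings}.
The positive part of (2) follows from $\square(\kappa)$ by \cite[Theorem~A$'$]{RZ}, as quoted in the introduction.
\end{proof}

\begin{remark} In this model, the inaccessibles below $\kappa$ form a nonreflecting stationary subset of $\reg(\kappa)$.
Hence, in the results of \cite{RZst} and \cite{BR} quoted in the introduction,
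neither $\diamondsuit^*(\kappa)$ nor $\diamondsuit(S)$ can be weakened to $\diamondsuit(\kappa)$.
\end{remark}

Our argument needs $\kappa$ to be inaccessible in $M$, so it does not reach below the first Mahlo cardinal. We also do not know that the measurable cardinal is necessary.

\begin{problem}\
\begin{enumerate}
\item Must the first inaccessible cardinal carry a Souslin tree?
\item What is the consistency strength of Souslin's hypothesis at the first Mahlo cardinal?
\end{enumerate}
\end{problem}

\end{document}
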